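\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\F}{\mathscr F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\oM}{\overline M}
\newcommand{\e}{\mathrm e}
\renewcommand{\d}{\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\cc}{{^\circ}}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
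\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\title{\bf Tightness and strong-coupling scaling limits\\ of the two-dimensional KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the KPZ equation in the plane with noise that is white in time and smooth in space. Its exponential moments are the semigroups of the Bose gas with a mollified delta potential. The coupling constant is arbitrary and fixed, and time tends to infinity, so the regime lies beyond the critical window. The main result proves that the space-time field of free energies, normalized by its standard deviation $\sigma(T)$ and viewed at the spatial scale $\sqrt{T\sigma(T)}$, is tight. Every limit point is a continuous, non-Gaussian random field with a zero-temperature composition law, and it governs the limits of the solutions by a variational formula. The central estimate is a lower bound on $\sigma(mT)/\sigma(T)$ by a power of $m$, uniformly in $T$. It yields the KPZ scaling relation up to constant factors at every large scale. The proof combines Ehrhard's inequality with a multiscale bound on how well the past of the noise predicts the position of the directed polymer.\medskip

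\noindent\emph{Keywords}: KPZ equation; delta-Bose gas; directed polymers; scaling limits; tightness; Ehrhard's inequality.\smallskip

\noindent\emph{Mathematics Subject Classification (2020)}: 60H15, 60K37, 82B44
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
This paper concerns the large-time behavior of the Kardar--Parisi--Zhang equation \cite{KPZ} in the plane:
\begin{align}\label{KPZ}
\partial_t h=\tfrac12\nabla^2 h+\tfrac12|\nabla h|^2+\sqrt\Lambda\,\xi^\varrho-\tfrac12\Lambda\|\varrho\|_2^2.
\end{align}
Here $\Lambda>0$ is the coupling constant, $\xi$ is a white noise on $\R\times\R^2$, $\varrho\in C_c^\infty(\R^2)$ is a probability density, and $\xi^\varrho(t,x)=\int\varrho(y-x)\xi(t,y)\d y$. Write $P_t$ for the transition density of planar Brownian motion, and set
\begin{align*}
H_{s,t}(w)&=\sqrt\Lambda\int_s^t\!\int_{\R^2}\varrho(y-w_v)\,\xi(\d v,\d y)-\tfrac12\Lambda\|\varrho\|_2^2(t-s),\\
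Z(s,x;t,y)&=P_{t-s}(y-x)\,E\big[\e^{H_{s,t}(B)}\big],
\end{align*}
where $E$ averages over a Brownian bridge $B$ from $(s,x)$ to $(t,y)$. The solution of \eqref{KPZ} is $h(t,y)=\log\int \e^{h(0,x)}Z(0,x;t,y)\d x$. The polymer measure $\mu_t$ is the law of the bridge from $(0,0)$ to $(t,0)$ reweighted by $\e^{H_{0,t}}$.

The $N$-th moments of $Z$ form the Feynman--Kac semigroup of $N$ particles with pair potential $\Lambda\phi$, where $\phi(x)=\int\varrho(y)\varrho(x+y)\d y$. Sending $\Lambda\to0$ and observing at times of order $\e^{4\pi/\Lambda}$ gives the critical window, where these semigroups converge to those of the delta-Bose gas \cite{BC,GQT}. Chen \cite{Chen} proved pointwise convergence by probabilistic methods, with the KPZ equation as a principal motivation. Much is now known in this window. The field $Z$ converges to the critical stochastic heat flow \cite{CSZ,Tsai}, a critical KPZ process has been constructed \cite{KPZprocess}, and the growth rate of the $N$-body binding energy has been identified \cite{FS}. Beyond the window, the decay of $Z$ and the free energy of lattice polymers are known up to constants in the exponent \cite{BCT,BN}, following \cite{Lacoin}.

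The physical prediction concerns later times. For every fixed $\Lambda>0$, the equation should flow to a strong-coupling fixed point at which diffusion is negligible. Heights should fluctuate as $T^\chi$ over distances $T^{(1+\chi)/2}$, with $\chi\approx0.24$ according to simulations \cite{HH}. In one dimension the fixed point is the directed landscape \cite{DOV,Wu}, whose construction rests on exact solvability. No such structure is known in two dimensions, and we know of no earlier tightness theorem in this regime.

To state the result, define
\[
\gamma=\lim_{t\to\infty}t^{-1}\E\log Z(0,0;t,0),\qquad \sigma(T)^2=\Var\log Z(0,0;T,0),\qquad R_T=\sqrt{T\sigma(T)},
\]
and
\[
\cL_T(s,x;t,y)=\frac{\log Z(sT,xR_T;tT,yR_T)-\gamma T(t-s)}{\sigma(T)},\qquad s<t,\quad x,y\in\R^2.
\]

\begin{thm}[Main result]\label{thm:main}
Fix any $\Lambda>0$. Every sequence $T\to\infty$ has a subsequence along which $\cL_T$ converges in law, locally uniformly on $\{s<t\}$. Every limit $\cL$ is locally H\"older continuous and has the following properties.
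\begin{enumerate}
\item[\rm(1$\cc$)] Its restrictions to disjoint time intervals are independent. For $s<u<t$, almost surely,
\[
\cL(s,x;t,y)=\max_{z\in\R^2}\big\{\cL(s,x;u,z)+\cL(u,z;t,y)\big\},\quad\forall\;x,y\in\R^2.
\]
\item[\rm(2$\cc$)] The law of $\widehat\cL(s,x;t,y)=\cL(s,x;t,y)+\frac{|y-x|^2}{2(t-s)}$ is invariant under space-time translations, time reversal, and the shears $(t,x)\mapsto(t,x+vt)$.
\item[\rm(3$\cc$)] $\cL(0,0;1,0)$ has variance one and negative mean, and $\cL$ is not a Gaussian field.
\item[\rm(4$\cc$)] Let $f$ be continuous with at most linear growth, and let $h$ solve \eqref{KPZ} with $h(0,x)=\sigma(T)f(x/R_T)$. For each $t>0$, along the same subsequence,
\[
\frac{h(tT,yR_T)-\gamma tT}{\sigma(T)}\longrightarrow\max_{x\in\R^2}\big\{f(x)+\cL(0,x;t,y)\big\}
\]
in law, locally uniformly in $y$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:main} rests on estimates that hold at every large scale. For $0<p\leq1$, put $\mathcal E(p)=\lim_t t^{-1}\log\E[Z(0,0;t,0)^p]-p\gamma$. Up to the term $p\gamma$, this is the analogue for a fractional number of particles of the binding energy of the Bose gas.

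\begin{thm}\label{thm:est}
There is a universal $\vep>0$ with the following property. For all $(\Lambda,\varrho)$, there are $c_*,C_*,T_*\in(0,\infty)$ such that for $T\geq T_*$ and $m\geq1$:
\begin{enumerate}
\item[\rm(1$\cc$)] $c_*m^\vep\leq\sigma(mT)/\sigma(T)\leq C_*\sqrt m\log(2m)$;
\item[\rm(2$\cc$)] $\E\exp\{c_*|\cL_T(0,0;1,0)|\}\leq2$ and $\E\cL_T(0,0;1,0)\leq-c_*$;
\item[\rm(3$\cc$)] $c_*\sqrt{T\sigma(T)}\leq\E\mu_T(|B_{T/2}|)\leq C_*\sqrt{T\sigma(T)}$;
\item[\rm(4$\cc$)] $c_*/T\leq\mathcal E(1/\sigma(T))\leq C_*/T$.
\end{enumerate}
\end{thm}

Part (3$\cc$) is the KPZ scaling relation with only constant factors lost. At the level of exponents, this relation was proved under unverified hypotheses in \cite{Chatterjee,AD}. Part (1$\cc$) implies $\sigma(T)\geq c_*T^\vep$, but its content is the uniformity in $T$. A lower bound on $\sigma(T)$ alone would allow arbitrarily long stretches of scales on which $\sigma$ is nearly constant, and would give no equicontinuity there. We do not prove that the limit is unique or that the exponent $\chi$ exists. The threshold $T_*$ is not controlled as $\Lambda\to0$.

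The closest earlier work is on rotationally invariant first-passage percolation. Basu, Sidoravicius and Sly \cite{BSS} proved concentration at the scale of the standard deviation, and scaling relations, for planar models, which correspond to one spatial dimension here. See also \cite{AB} for fluctuation bounds in general dimensions. We borrow from \cite{BSS} the idea of passing from one record scale to the next. In one spatial dimension, growth of the fluctuations comes from the classical first-order variance bound \cite{WA,NP,CY}. In two dimensions that bound is marginal and gives no power of $m$.

Our proof improves the first-order bound as follows. Each space-time block contributes to the variance through the conditional probability, given the past, that the polymer visits it. Hence the variance is large if the past predicts the position of the polymer. Suppose that the fluctuations grow slowly over a window of scales. Ehrhard's inequality then shows that blocks much better than those the polymer typically uses are available nearby. Since the polymer passes them up, the noise around its position must be unusually favorable at the scales of the window. These rare events multiply across windows and predict the position well enough to force growth. To make the argument uniform in the starting scale, we replace the microscopic noise by block events and apply the Harris inequality.

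Several other tools come from earlier work. The use of shear invariance for polymers goes back at least to \cite{Mejane,CY}. The bound on nonrandom fluctuations follows Alexander's method \cite{Alexander} with fractional moments as in \cite{Lacoin}. The form of Ehrhard's inequality used here is the one exploited in \cite{PV}, and a different Gaussian convexity property has been applied to the stochastic heat flow in \cite{LX}.

Section~\ref{sec:scales} proves the uniform growth estimate. Section~\ref{sec:limits} derives the two theorems, and Section~\ref{sec:aux} collects auxiliary facts.\medskip

\noindent{\bf Frequently used notation.} The constants $c,C\in(0,\infty)$ are universal, while $c_*,C_*$ may depend on $(\Lambda,\varrho)$. They may change from line to line. For $t\geq1$, $\ell(t)=\ell_*+\log t$, where $\ell_*\geq1$ is fixed in Lemma~\ref{lem:micro}. We write $D_\rho(x)$ for the closed disc of radius $\rho$ around $x$, $D_\rho=D_\rho(0)$, and $\F_s$ for the $\sigma$-field of the noise up to time $s$. The variable $G$ is standard normal, and $\|X\|_{\exp}=\inf\{a>0:\E\e^{|X|/a}\leq2\}$.

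\section{Growth of fluctuations across scales}\label{sec:scales}
From now on, we multiply $Z(s,x;t,y)$ by $\e^{-\gamma(t-s)}$ without changing the notation. Set
\begin{gather*}
L(s,x;t,y)=\log\frac{Z(s,x;t,y)}{P_{t-s}(y-x)},\qquad L_t=L(0,0;t,0),\qquad\Delta(t)=-\E L_t,\\
r(T)=\sup_{t\leq T}\E|L_t|,\qquad Q(T)=\sup_{t\leq T}\|L_t\|_{\exp},\\
M(t,\rho)=\max_{z,y\in D_\rho}L(0,z;t,y),\qquad\oM(t,\rho)=\log\iint_{D_\rho^2}\e^{L(0,z;t,y)}\d z\,\d y.
\end{gather*}
We have $r\leq Q$, and both functions are finite and continuous on $[1,\infty)$ by Section~\ref{sec:aux}. By Lemma~\ref{lem:Ehr}, $L_t$ has the law of $\psi_t(G)$ for a convex nondecreasing function $\psi_t$.

Three elementary facts are used throughout. First, $\xi(v,\cdot+g(v))$ is a white noise for every deterministic continuous $g$. Hence $L$ is invariant in law under shears, as well as under translations and time reversal. In particular, for fixed $s<t$, it is a stationary field in $(x,y)\in\R^4$.

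Second, by the Chapman--Kolmogorov equation, $\e^{L_{t_1+\dots+t_k}}$ is an average, over the intermediate positions of a Brownian bridge, of products of $k$ independent factors distributed as $\e^{L_{t_i}}$. Jensen's inequality then shows that $\gamma$ exists, $\Delta\geq0$, $\Delta(t)=o(t)$, and $t\mapsto\E\e^{pL_t}$ is supermultiplicative for $0<p\leq1$. It also gives
\begin{align}\label{subadd}
\E|L_t|\leq2\E(L_t)_-\leq2\lceil t/\tau\rceil\,r(\tau).
\end{align}

Third, let $\nu$ be a probability measure, let $E_a$ be jointly measurable events, and put $Y=\nu\{a:E_a\mbox{ occurs}\}$. Then
\begin{align}\label{Fub}
\begin{split}
\inf_a\P(E_a)\geq q&\Longrightarrow\P(Y\geq q/2)\geq q/2,\\
\inf_a\P(E_a)\geq1-\eta&\Longrightarrow\P(Y\geq1/2)\geq1-2\eta.
\end{split}
\end{align}

\subsection{A-priori bounds}
The first lemma connects prescribed endpoints to the best part of a slab.

\begin{lem}\label{lem:connect}
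Let $a,b,t,\rho\geq1$, $\eta\in(0,1)$, and let $\nu$ be a probability measure on $D_\rho^2$. Conditionally on the noise in $[0,t]$, with probability at least $1-\eta$,
\[
\log\int Z(-a,x;t+b,x')\nu(\d x,\d x')\geq\oM(t,\rho)-\frac{8r(a\vee b)}\eta-\frac{C\rho^2}{a\wedge b\wedge t}-C\ell(a+b+t).
\]
\end{lem}
\begin{proof}
Restrict the positions $z,y$ at times $0,t$ to $D_\rho$, and bound the three heat kernels from below by $[2\pi(a+b+t)]^{-1}\e^{-2\rho^2/(a\wedge b\wedge t)}$. What remains is $\e^{\oM(t,\rho)}$ times the average of $\exp\{L(-a,x;0,z)+L(t,y;t+b,x')\}$ against a probability measure determined by the noise in $[0,t]$. Each of the two terms in the exponent is at least $-4r(a\vee b)/\eta$ with probability at least $1-\eta/4$. Apply \eqref{Fub}.
\end{proof}

\begin{lem}\label{lem:box}
Let $t,\rho\geq1$.
\begin{enumerate}
\item[\rm(1$\cc$)] For $n\geq1$, $\P\big(M(t,\rho)\geq C[r(3nt)+\rho^2/t+\ell(nt)]\big)\leq4/n$.
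\item[\rm(2$\cc$)] For $1\leq a\leq t$ and $0<\lambda\leq1/2$,
\[
\E\e^{\lambda M(t,\rho)}\leq2\exp\big\{C\lambda[r(a)+\rho^2/a+\ell(t)]\big\}\big(\E\e^{2\lambda L_{t+2a}}\big)^{1/2}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1$\cc$) It suffices to prove the bound $2/n$ for integers $n$. Write $J$ for the expression in square brackets, and suppose that $q=\P(\oM(t,\rho+1)\geq y)\geq1/n$. For $n\leq k<2n$, let $E_k$ be the event that the copy of $\oM(t,\rho+1)$ on the slab $[kt,(k+1)t]$ is at least $y$. Let $E_k'=E_k\cap\{L_{3nt}\geq y-CJ\}$. Lemma~\ref{lem:connect} gives $\P(E_k')\geq q/2$. Since the $E_k$ are independent, $Y=\sum_k\1_{E_k'}$ satisfies $\E Y\geq nq/2$ and $\E Y^2\leq nq+(nq)^2$. Thus $\P(Y>0)\geq1/8$, and Markov's inequality gives $y-CJ\leq8r(3nt)$. Therefore $\P(\oM(t,\rho+1)\geq CJ)<1/n$ for a larger $C$. Pass from $\oM$ to $M$ by \eqref{Xi}, using $\ell(t+\rho)\leq C\ell(t)+\rho^2/t$.

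(2$\cc$) Lemma~\ref{lem:connect} with $\eta=1/2$ bounds $\E\e^{2\lambda\oM(t,\rho+1)}$ in terms of $\E\e^{2\lambda L_{t+2a}}$. Conclude by the Cauchy--Schwarz inequality and \eqref{Xi}.
\end{proof}

\begin{lem}\label{lem:disp}
For $0\leq s<s+\tau\leq t$ and $\lambda>0$,
\begin{align}
\E\mu_t(|B_{s+\tau}-B_s|\geq\lambda)&\leq4\e^{-\lambda^2/(16\tau)}+8\P\big(|L_t|\geq\lambda^2/(32\tau)\big),\label{disp1}\\
\E\mu_t(|B_\tau|)&\leq C\sqrt{\tau(1+\E|L_t+\Delta(t)|)}.\label{disp2}
\end{align}
If $A\geq1\vee\|L_t\|_{3/2}$ and $b\geq1$, then
\begin{align}\label{tube}
\E\mu_t\Big(\max_{v\leq t}|B_v|\geq b\sqrt{tA}\Big)\leq Cb^{-3}.
\end{align}
\end{lem}
\begin{proof}
For $\theta\in\R^2$, put $L^\theta=L_t+\log\mu_t(\e^{\theta\cdot(B_{s+\tau}-B_s)})$. By the Cameron--Martin formula, the tilt amounts to a deterministic shift of the bridge, which can be absorbed into the noise. Hence $L^\theta$ has the law of $L_t+\frac12|\theta|^2\tau(1-\tau/t)$. Chernoff's bound with $\theta=\pm(\lambda/2\tau)e_i$, $i=1,2$, gives \eqref{disp1}. For $\vartheta>0$, Jensen's inequality gives
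\begin{align}\label{disp3}
\vartheta\,\mu_t(|B_{s+\tau}-B_s|)\leq2\log2+\sum_{\theta=\pm\vartheta e_i}(L^\theta-L_t)_+.
\end{align}
Take $s=0$ and optimize in $\vartheta$ to obtain \eqref{disp2}. On the event in \eqref{tube}, some dyadic interval of length $2^{-i}t$ carries an increment of size at least $cb2^{-i/8}\sqrt{tA}$. By \eqref{disp1}, this has probability at most $C\sum_i2^i(b^22^{3i/4})^{-3/2}\leq Cb^{-3}$.
\end{proof}

The next proposition bounds the growth of $Q$ from above, starting from any scale.

\begin{prop}\label{prop:upper}
Let $T\geq4$, $A\geq Q(T)+\ell(T)$, $m\geq1$ and $t=mT$.
\begin{enumerate}
\item[\rm(1$\cc$)] $\E\e^{L_t/(2A)}\leq C^m$, and $|\psi_t(z)-\psi_t(0)|\leq CA(\sqrt m|z|+z^2)$ for all $z\in\R$.
\item[\rm(2$\cc$)] If $m\geq3$ and $A'\geq A\vee\|L_t+\Delta(t)\|_{\exp}$, then $\Delta(t)\leq CA'\log(mA'/A)$.
\item[\rm(3$\cc$)] $Q(mT)\leq CA\sqrt m\log(2m)$.
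\end{enumerate}
\end{prop}
\begin{proof}
Partition the plane into squares of side $R=\sqrt{TA}$. Decompose a bridge on $[0,kt']$ according to the squares it occupies at the multiples of $t'$. A sequence of squares with labels $z_i\in\Z^2$ has bridge probability at most $k\prod_{i<k}\exp\{-cR^2(|z_i-z_{i-1}|-2)_+^2/t'\}$. By stationarity, independence of slabs, and subadditivity of $x\mapsto x^\lambda$, we get for $0<\lambda\leq1$
\begin{align}\label{CG}
\E\e^{\lambda L_{kt'}}\leq k\Big[C\Big(1+\frac{t'}{\lambda R^2}\Big)\E\e^{\lambda M(t',R)}\Big]^k.
\end{align}

For (1$\cc$), take $k=\lceil3m\rceil$, $t'=t/k$ and $\lambda=1/(2A)$. Lemma~\ref{lem:box} (2$\cc$) with $a=t'$ gives $\E\e^{\lambda M(t',R)}\leq C$, which proves the first bound. It follows that $\psi_t(z)\leq CA(m+z^2)$ for $z\geq0$. Also $\psi_t(0)\geq-CAm$ by \eqref{subadd}. Now apply \eqref{CV}.

For (2$\cc$), take $t'=t-2T$ and $\lambda=1/(2A')$. Lemma~\ref{lem:box} (2$\cc$) with $a=T$ gives $\E\e^{\lambda M(t',R)}\leq Cm^C\e^{-\lambda\Delta(t)}$. The left-hand side of \eqref{CG} is at least $\e^{-\lambda\Delta(kt')}=\e^{-o(k)}$ as $k\to\infty$. So the square bracket is at least one, which proves (2$\cc$).

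Finally, (1$\cc$) allows $A'=CA\sqrt m$ in (2$\cc$). Together with \eqref{subadd} for $m<3$, this gives (3$\cc$).
\end{proof}

We also need to know that a long polymer mostly passes through ordinary blocks. Fix $t_1$. Under the measure $\bP$, let $t$ be uniform on $[t_1,2t_1]$, let $s$ be uniform on $[t/3,2t/3]$, let $\xi$ be an independent noise, and let $B$ be sampled from $\mu_t$. This law is invariant under reversing time on $[0,t]$.

\begin{lem}\label{lem:palm}
Let $1\leq\tau\leq t_1/20$ and $\tau(1+r(\tau))\leq20\rho^2$.
\begin{enumerate}
\item[\rm(1$\cc$)] $\bE|B_{s\pm\tau}-B_s|\leq C\rho$.
\item[\rm(2$\cc$)] Let $X$ be the point of $\rho\Z^2$ nearest to $B_s$. Let $E(s,x)$ be events that depend only on the noise in $[s-\tau,s+\tau]$ and have probability at most $\eta<1/2$. Then $\bP(E(s,X))\leq C/\log(1/\eta)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1$\cc$) Fix $t$ and $0<s<s+\tau<t$. Put $u(z)=Z(0,0;s,z)$, $v(y)=Z(s+\tau,y;t,0)$, and
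\[
\underline L=\log\frac1{P_t(0)}\iint u(z)P_{\tau/2}(y-z)\e^{L(s,z;s+\tau,y)}v(y)\d z\,\d y.
\]
Since $P_\tau(w)\e^{\theta\cdot w}\geq\frac12\e^{-|\theta|^2\tau/2}P_{\tau/2}(w)$, we have $L^\theta\geq\underline L-\log2-|\theta|^2\tau/2$ for all $\theta$, including $\theta=0$. For fixed $w$, the integral $\int u(z)v(z+w)\d z$ has the law of $P_{t-\tau}(w)\e^{L_{t-\tau}}$. Apply Jensen's inequality first in the middle slab and then in $w$. As $P_{t-\tau/2}(0)\geq P_t(0)$, this gives $\E\underline L\geq-\Delta(\tau)-\Delta(t-\tau)$. Therefore
\[
\E(L^\theta-L_t)_+\leq\E\big[L^\theta-\underline L+\log2+|\theta|^2\tau/2\big]\leq|\theta|^2\tau+\log2+\Delta(\tau)+\Delta(t-\tau)-\Delta(t).
\]
The average of $\Delta(t-\tau)-\Delta(t)$ over $[t_1,2t_1]$ is at most $\tau r(t_1)/t_1\leq4r(\tau)$ by \eqref{subadd}. Take $\vartheta=\rho/\tau$ in \eqref{disp3}. We obtain $\E\mu_t(|B_{s+\tau}-B_s|)\leq\rho g(t)$ for all $s$, where $g\geq1$ has average at most $C$.

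(2$\cc$) Fix $t$ and $s_0\in[t/3,t/3+2\tau)$. Put $s_i=s_0+2i\tau$ for $0\leq i<k=\lceil t/(6\tau)\rceil$, and let $X_i$ be the lattice point nearest to $B_{s_i}$. A $\Z^2$-valued variable $Y$ has entropy at most $C+\E|Y|$. By \eqref{disp2} and \eqref{subadd}, $\bE|X_0|\leq Ck\rho$. Together with (1$\cc$), this shows that $(X_i)$ has entropy at most $Ckg(t)$. For a deterministic sequence $(x_i)$, the events $E(s_i,x_i)$ are independent. Hence \eqref{DV} gives
\[
\log(1/\eta)\sum_i\bP\big(E(s_i,X_i)\,\big|\,t\big)\leq Ckg(t)+k\log2.
\]
Average over $s_0$ and $t$.
\end{proof}

\subsection{Superlogarithmic growth}
The errors $\ell(t)$ above come from positive temperature. We now show that they are negligible for every $\Lambda>0$.

\begin{prop}\label{prop:superlog}
$r(t)/\log t\to\infty$ as $t\to\infty$.
\end{prop}
\begin{proof}
{\bf Step 1.} We claim that for every $p\in(0,1/4)$ there are $t_0,y\geq1$ with $\P(L_{t_0}\geq y)>\e^{-py}$. Suppose not, and let $C'$ denote constants depending on $(p,\Lambda,\varrho)$. Then $\psi_t(z)\leq C'(1+z^2)$ for $t\geq1$ and $z\geq0$. By \eqref{CV} with $m=1+|\psi_t(0)|$,
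\[
|\psi_t(z)-\psi_t(0)|\leq C'(\sqrt m|z|+z^2).
\]
Taking expectations gives $|\psi_t(0)+\Delta(t)|\leq C'\sqrt m$, and so $m\leq2\Delta(t)+C'$. It follows that
\begin{align}\label{stage1}
\sigma(t)^2\leq C'(1+\Delta(t)),\qquad\psi_t(z)\leq-0.99\Delta(t)+C'(1+z^2).
\end{align}

Let $t\geq3$ and $s\in[t/3,2t/3]$. The law of $B_s$ under $\mu_t$ has nonnegative relative entropy with respect to its law under the bridge. This says that
\[
L_t\leq\mu_t\big(L(0,0;s,B_s)+L(s,B_s;t,0)\big).
\]
Let $I_s$ be the mutual information between $B_s$ and $\F_s$, where $B$ is sampled from $\mu_t$. By stationarity, \eqref{DV} and \eqref{stage1}, the first term on the right has mean at most $-0.99\Delta(s)+C'(1+I_s)$. The second term is symmetric. By Lemma~\ref{lem:CO} and Jensen's inequality, the average of $I_s$ over $[t/3,2t/3]$ is at most $C_*+3\log(1+\sigma(t))$. Averaging over $s$ and using \eqref{stage1}, we get
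\[
1.98\cdot3\int_{1/3}^{2/3}\Delta(at)\d a\leq1.01\Delta(t)+C'.
\]
By Proposition~\ref{prop:upper} (3$\cc$), $W(u)=\int_u^\infty\Delta(t)t^{-1.6}\d t$ is finite. Integrating the last inequality gives $(1.98\cdot3^{-0.6}-1.01)W(u)\leq C'u^{-0.6}$ for $u\geq3$, and the coefficient on the left is positive. Thus $\Delta$, and hence $\sigma$, is bounded along a sequence of times tending to infinity. This contradicts Lemma~\ref{lem:CO}, which gives $(1+\sigma(t))^3\geq c_*\log(t-1)$.

\step2 Take $t_0,y$ from Step 1, and put $q_k=\e^{-kpy}$. For each choice of intermediate positions, the $k$ factors making up $\e^{L_{kt_0}}$ are all at least $\e^y$ with probability at least $q_k$. By \eqref{Fub}, $\P(L_{kt_0}\geq ky/2)\geq q_k/2$ for large $k$. Lemma~\ref{lem:box} (1$\cc$) with $n=9/q_k$ then gives $ky/2\leq Cr(S_k)+C\ell(S_k)$, where $S_k=27kt_0/q_k$. Since $\log S_k\sim kpy$ and $r$ is monotone, $\liminf r(t)/\log t\geq c/p-1$. Let $p\to0$.
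\end{proof}

\subsection{Windows of slow growth}
The following definition involves universal constants $K\geq3$, $d\in\mathbb N$ and $n_0$, which will be chosen in this order. Afterwards we fix $T_0=T_0(\Lambda,\varrho)$ so large that $\ell(t)/r(t)$ is smaller, for all $t\geq T_0$, than any of the finitely many universal constants required below. This is possible by Proposition~\ref{prop:superlog}. We also require $T_0\geq100$, $r(T_0)\geq Kr(1)$ and $\operatorname{supp}\varrho\subset D_{\sqrt{T_0}/2}$.

\begin{defi}
A pair $(\tau,n)$ with $\tau\geq T_0$ and $n\geq n_0$ is a {\bf window} if
\begin{gather}
\E|L_\tau|=r(\tau),\qquad r(k\tau)\leq k^{3/5}r(\tau)\quad\forall\;k\geq1,\label{regular}\\
r(\tau/n)\leq r(\tau)/K,\qquad r(n^d\tau)\leq K^{2d}r(\tau).\label{window}
\end{gather}
\end{defi}

By the choice of $T_0$, every error $C\ell(n^d\tau)$ below is at most $r(\tau)/100$. The next lemma shows that very good blocks have probability polynomial in $n$.

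\begin{lem}\label{lem:tail}
For a sufficiently large universal $K$, every window satisfies, with $r=r(\tau)$,
\[
\|L_\tau\|_{3/2}\leq Cr\quad\mbox{and}\quad\P(L_\tau\geq br)\geq n^{-C_0b^2},\quad\forall\;b\geq1.
\]
The constants $C,C_0$ do not depend on $d$.
\end{lem}
\begin{proof}
Write $\psi=\psi_\tau$. Lemma~\ref{lem:box} (1$\cc$) and \eqref{regular} give $\P(L_\tau\geq Ck^{3/5}r)\leq4/k$ for $k\geq1$. Also, $|\psi(0)|+|\psi(1)|\leq Cr$, so $\psi(z)\geq-Cr(1+|z|)$ by convexity. The first assertion follows.

\step1 We show that $\P(L_\tau\geq-0.9r)\geq n^{-2}$. Put $\tau_-=(\tau/n)\vee1$ and $\tau'=\tau-2\tau_-$, so that $r(\tau_-)\leq r/K$. Since $\E|L_{2\tau'}|\leq2^{3/5}r$, we have $\P(L_{2\tau'}\geq-1.7r)\geq0.108$. For $\rho=C\sqrt{\tau r}$, \eqref{disp1} gives $\mu_{2\tau'}(B_{\tau'}\in D_\rho)\geq1/2$ with probability at least $0.992$. So with probability at least $0.1$,
\[
\max_{y\in D_\rho}\big\{L(0,0;\tau',y)+L(\tau',y;2\tau',0)\big\}\geq-1.7r-\log2.
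\]
By time reversal, $\max_{y\in D_\rho}L(0,0;\tau',y)\geq-0.86r$ with probability at least $0.05$. Cover $D_\rho$ by $CKn$ discs of radius $\rho_-=\sqrt{\tau_-r/K}$. Stationarity gives $\P(M(\tau',\rho_-)\geq-0.86r)\geq c/(Kn)$. Now apply \eqref{Xi}, and then Lemma~\ref{lem:connect} with $a=b=\tau_-$ and $\eta=1/2$. For large $n_0$,
\[
\P\big(L_\tau\geq-0.86r-Cr/K-C\ell(n\tau)\big)\geq c/(Kn)\geq n^{-2}.
\]
The claim follows if $K$ is large.

\step2 Define $z_n$ by $\P(G\geq z_n)=n^{-2}$, so that $\psi(z_n)\geq-0.9r$. Suppose that the left derivative of $\psi$ at $z_n$ is at most $0.02r/z_n$. Convexity then gives $\psi(z)\geq-0.9r-0.02r(1+|z|)$ for all $z$, whence $\E\psi(G)_-\leq0.94r$. By Jensen's inequality $\psi(0)\leq\E L_\tau\leq0$, so $\psi\leq0.02r$ on $(-\infty,z_n]$. H\"older's inequality gives $\E\psi(G)_+\leq0.02r+Crn^{-2/3}$. For large $n_0$, this contradicts $\E|L_\tau|=r$.

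Therefore $\psi(kz_n)\geq-0.9r+0.02(k-1)r$ for $k\geq1$. Take $k=100b$ and use $z_n^2\leq4\log n$.
\end{proof}

The next proposition is the central step. In each window, the position of the polymer is marked by a rare event in the past.

\begin{prop}\label{prop:window}
The constants $d$ and $n_0$, and a universal $\theta>0$, can be chosen so that the following holds. Let $(\tau,n)$ be a window with $n^d\tau\leq t_1/20$. Let $1\leq R\leq\sqrt{\tau r(\tau)}$, and let $X$ be the point of $R\Z^2$ nearest to $B_s$. Then there are events $\cB(s,x)\in\F_{s-\tau}$ such that
\[
\P\big(\cB(s,x)\,\big|\,\F_{s-n^d\tau}\big)\leq n^{-\theta}\quad\forall\;s,x,\qquad\mbox{and}\qquad\bP(\cB(s,X))\geq0.15.
\]
\end{prop}
\begin{proof}
Write $r=r(\tau)$. Universal constants $a\geq3$ and $b\geq1$ are chosen in Steps 2 and 4, independently of $d$. Put
\[
q=n^{-C_0b^2},\qquad S=nq^{-4}\tau,\qquad\rho_1=a\sqrt{\tau r},\qquad\rho_2=a\sqrt{Sr(S)},
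\]
and fix an integer $d\geq4C_0b^2+3$. Then $3nS\leq n^d\tau$, and so $r(3nS)\leq K^{2d}r$.

\step1 We define the events. Let $u(z)=Z(0,0;s-S,z)$ and
\[
A(x,w)=\log\int_{D_{\rho_2}(x)}\int_{D_{\rho_1}(x+w)}u(z)Z(s-S,z;s-\tau,y)\d y\,\d z.
\]
Given $\F_{s-S}$, $A(x,0)$ has the law of $\psi(G)$ for a convex nondecreasing $\psi$. With $\P(G\leq z_0)=0.01$, set
\[
\fm(x)=\psi(z_0),\qquad\cB(s,x)=\{A(x,0)\geq\fm(x)+r\}.
\]
Let $A',\fm',\cB'$ be the time-reversed objects, built from the noise in $[s+\tau,t]$.

Let $A_0$ be the value of $A(x,0)$ with $Z(s-S,z;s-\tau,y)$ replaced by the heat kernel. Then $A(x,0)-A_0$ is the logarithm of an average of $\e^L$. Jensen's inequality gives $\E(\psi(G)-A_0)_-\leq r(S)$, so $\psi(z_0)\geq A_0-100K^{2d}r$. Lemma~\ref{lem:box} (1$\cc$) gives $\psi(z_1)\leq A_0+Ca^2K^{2d}r$, where $\P(G\geq z_1)=5/n$. By convexity, $\psi(z)<\psi(z_0)+r$ for $z\leq z_0+c(z_1-z_0)/(a^2K^{2d})$. Since $z_1\sim\sqrt{2\log n}$, we get $\P(\cB(s,x)|\F_{s-S})\leq n^{-\theta}$ for some $\theta=\theta(a,K,d)>0$ and large $n_0$.

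\step2 We bound the contribution of the polymer's own route. For a set $\Gamma$ of paths, write $\cZ(\Gamma)=Z(0,0;t,0)\mu_t(\Gamma)$, and put $\cZ=Z(0,0;t,0)$. Let
\[
\Gamma_x=\{B_{s\pm\tau}\in D_{\rho_1}(x),\ B_{s\pm S}\in D_{\rho_2}(x)\}.
\]
By Lemma~\ref{lem:palm} (1$\cc$), we can fix $a$ so that $\bP(B\in\Gamma_X)\geq0.98$. By Lemma~\ref{lem:box} (1$\cc$) and \eqref{regular}, the maximum of $L(s-\tau,\cdot\,;s+\tau,\cdot)$ over the square of a fixed disc of radius $2\rho_1$ exceeds $C_1r$ with probability as small as we wish, for a universal $C_1$. Apply Lemma~\ref{lem:palm} (2$\cc$) with $\rho=\sqrt{\tau r}$. For a suitable $C_1$, with $\bP$-probability at least $0.98$,
\begin{align}\label{own}
\log\cZ(\Gamma_X)\leq A(X,0)+A'(X,0)+C_1r.
\end{align}

\step3 We construct a competing route. Resample the noise in $[s-S,s+S]$ independently, and mark the resampled quantities with a tilde. Put $\Gamma^+_x=\{B_{s-S}\in D_{\rho_2}(x)\}$. We claim that, given $(t,s,\xi,B)$, with probability at least $0.95$,
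\begin{align}\label{competitor}
\log\widetilde\cZ(\Gamma^+_X)\geq\fm(X)+\fm'(X)+(b-C_2)r,
\end{align}
where $C_2$ depends only on $a$.

Write $x=X$, $\lambda=Cq^{-1/3}\sqrt{\tau r}$ and $k=\lceil10/q\rceil$. For $1\leq i\leq k$, put $w_i=3i\lambda e_1$. Consider the resampled partition function from $(s-\tau/2,x+w_i)$ to $(s+\tau/2,x+w_i)$, restricted to paths in $D_\lambda(x+w_i)$. These $k$ variables are independent. By Lemma~\ref{lem:tail} and \eqref{tube}, each is at least $\frac12P_\tau(0)\e^{br}$ with probability at least $q/2$. So with probability at least $0.99$, this happens for some $i$. Let $w=w_i$ for the first such $i$. For large $n_0$, $|w|\leq q^{-2}\sqrt{\tau r}=\sqrt{Sr/n}$. By \eqref{Xi} and a union bound over $i$, outside a further event of probability $0.01$, the copy of $\oM(\tau,\rho_1)$ centered at $x+w$ is at least $(b-1)r$.

Condition on the resampled noise in $[s-\tau/2,s+\tau/2]$, which determines $w$. Shifting $y$ by $w$ in the definition of $A$ preserves the law of the field $L$. It decreases the logarithm of the heat kernel by at most
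\[
\frac{|w|^2+4\rho_2|w|}{2(S-\tau)}\leq\frac rn+\frac{4aK^dr}{\sqrt n}\leq r
\]
for large $n_0$. Hence each of $\widetilde A(x,w)\geq\fm(x)-r$ and $\widetilde A'(x,w)\geq\fm'(x)-r$ holds with probability at least $0.99$. Finally,
\[
\widetilde\cZ(\Gamma^+_x)\geq\e^{\widetilde A(x,w)+\widetilde A'(x,w)}\int\widetilde Z(s-\tau,y;s+\tau,y')\nu(\d y,\d y'),
\]
where $\nu$ is a probability measure on $D_{\rho_1}(x+w)^2$ that does not depend on the noise in the two connecting slabs of length $\tau/2$. Lemma~\ref{lem:connect} with $\eta=0.01$ proves \eqref{competitor}.

\step4 A path belongs to at most $S^3$ of the sets $\Gamma^+_x$, $x\in R\Z^2$. Hence $\sum_x\widetilde\cZ(\Gamma^+_x)\leq S^3\widetilde\cZ$. On the event $\{\cZ\geq\widetilde\cZ\}$, the sets $\Gamma_x$ with $\cZ(\Gamma_x)<S^{-4}\widetilde\cZ(\Gamma^+_x)$ thus have total $\mu_t$-mass at most $1/S\leq0.01$. By exchangeability, $\{\cZ\geq\widetilde\cZ\}$ has probability at least $1/2$. Therefore, with probability at least $1/2-0.01-0.02-0.02-0.05=0.4$, both \eqref{own} and \eqref{competitor} hold and $\cZ(\Gamma_X)\geq S^{-4}\widetilde\cZ(\Gamma^+_X)$. Choose $b=C_1+C_2+3$. On this event,
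\[
A(X,0)-\fm(X)+A'(X,0)-\fm'(X)\geq3r-4\log S\geq2r.
\]
So $\cB(s,X)$ or $\cB'(s,X)$ occurs. These two events have the same $\bP$-probability by time reversal, which completes the proof.
\end{proof}

We increase $n_0$ once more so that $n_0^{\theta/40}\geq2$. The last lemma of this subsection finds many windows when $Q$ grows slowly.

\begin{lem}\label{lem:select}
Let $\vep>0$ be a sufficiently small universal constant. Suppose that $T\geq T_0$,
\[
r(m_0T)\geq K^{2d+2}Q(T),\qquad Q(mT)\leq m^\vep Q(T),
\]
and that $m$ is large in terms of $m_0$. Then there are windows $(\tau_j,n_j)$ such that $r(\tau_j)\geq Q(T)$, the intervals $[\tau_j,n_j^d\tau_j)$ are disjoint subsets of $[T,m^{1/20}T]$, and $\sum_j\log n_j\geq(\log m)/(80d)$.
\end{lem}
\begin{proof}
Put $\varphi(x)=\log[r(T\e^x)/Q(T)]$ for $x\geq0$, and $\bar x=(\log m)/20$. This function is continuous and nondecreasing, $\varphi(0)\leq0$, and $\varphi(\log m)\leq\vep\log m$. Proposition~\ref{prop:upper} (3$\cc$) gives $\varphi(x)\leq C+0.55x$. For $j\geq1$, let $x_j$ be the first point where $\varphi=j\log K$. Let $J$ be the last index with $x_J\leq\bar x$, so that $J\leq\vep\log m$.

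For $2\leq j\leq J$, let $y_j$ be the largest maximizer of $\varphi(x)-0.6x$ over $[x_j,\infty)$. Then $y_j\leq12\bar x+C\leq\log m$. Since $\varphi<\varphi(y_j)$ on $[0,y_j)$, the scale $\tau_j=T\e^{y_j}$ satisfies \eqref{regular}. If $x_i\in[x_j,y_j]$, then $y_i=y_j$. Thus $\bigcup_j[x_j,y_j]$ is a disjoint union of intervals, over each of which $\varphi$ has average slope at least $0.6$. Its length is at most $2\vep\log m$.

Define
\begin{gather*}
b_j=(x_{j+2d}\wedge\bar x)-x_j,\qquad e_j=(y_j-x_j)\wedge b_j,\\
g_j=b_j-(d+1)e_j-d(x_j-x_{j-1})-d\log n_0.
\end{gather*}
If $g_j>0$, then $e_j=y_j-x_j$, and we define $n_j$ by $d\log n_j=b_j-e_j\geq g_j$. We have $n_j\geq n_0$, $\tau_j/n_j\leq T\e^{x_{j-1}}$, and $n_j^d\tau_j=T\e^{x_{j+2d}\wedge\bar x}$. Hence $(\tau_j,n_j)$ is a window.

Every point of $[x_{2d+2},\bar x)$ lies in $2d$ of the intervals $[x_j,x_j+b_j)$, and no point lies in more. Since $x_{2d+2}\leq\log m_0$,
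\[
\sum_{j=2}^Jg_j\geq2d(\bar x-\log m_0)-4d(d+1)\vep\log m-d\bar x-d\vep(\log m)\log n_0\geq\frac{d\bar x}2.
\]
Some residue class modulo $2d$ therefore has $\sum(g_j)_+\geq\bar x/4$. Its windows have the required properties.
\end{proof}

\subsection{Block events as a renormalized noise}
We now prove growth starting from a single scale $T\geq T_0$. Write $Q=Q(T)$ and $R=\sqrt{TQ}$. Let $Z^{b}$ denote the partition function restricted to paths that stay in $D_{bR}$. For universal constants $a_0,\eta_0,C_3$ chosen in the next proof, consider the conditions
\begin{align}
\P\Big(\max_{z,y\in D_{a_0R}}|L(0,z;T,y)|>\kappa Q\Big)&\leq\eta_0,\label{H1}\\
\P\Big(\log\iint_{D_R^2}Z^b(0,z;T,y)\d z\,\d y\geq C_3\kappa Q\Big)&\geq q.\label{H2}
\end{align}

\begin{prop}\label{prop:propagate}
There is a universal $\vep\in(0,1/2)$ with the following property. If $T\geq T_0$ satisfies \eqref{H1} and \eqref{H2} for some $\kappa,b\geq1$ and $q>0$, then $Q(mT)>m^\vep Q(T)$ for all $m\geq m_1$, where $m_1$ depends only on $(b,q)$.
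\end{prop}
\begin{proof}
Suppose that $Q(mT)\leq m^\vep Q$ for a large $m$. Use the measure $\bP$ with $t_1=mT/2$, and let $X$ be the point of $R\Z^2$ nearest to $B_s$.

\step1 We first bound the variance from below. For $x\in R\Z^2$, write $D=D_{a_0R}(x)$, and let $\Gamma_x$ now be the set of paths that lie in $D$ at the four times $s\pm T/2$ and $s\pm3T/2$. Let $\mathcal G_x$ be the event that $|L|\leq\kappa Q$ on $D^2$ for each of the three slabs between these times. By Lemma~\ref{lem:palm} and \eqref{subadd}, we can fix $a_0\geq1$ and $\eta_0$ so that
\begin{align}\label{basegood}
\bP(B\in\Gamma_X,\ \mathcal G_X)\geq0.96.
\end{align}

Let $E_x$ be the translate of the event in \eqref{H2} to the point $x$ and the middle slab $[s-T/2,s+T/2]$. Write
\[
\cZ(\Gamma_x)=\iint_{D^2}u(z)Z(s-T/2,z;s+T/2,y)v(y)\d z\,\d y,
\]
where $u$ and $v$ are the partition functions before and after the middle slab, restricted to paths in $D$ at the times $s-3T/2$ and $s+3T/2$, respectively. Put $\mathcal W=\e^{C_3\kappa Q}\inf_Du\,\inf_Dv$. This variable does not depend on the middle slab, and $\cZ(\Gamma_x)\geq\mathcal W$ on $E_x$. On $\mathcal G_x$, both $\sup_Du/\inf_Du$ and $\sup_Dv/\inf_Dv$ are at most $\e^{(2\kappa+2a_0^2)Q}$, and the middle kernel has integral at most $|D|\e^{\kappa Q}$. So for large $C_3$, we have $\mathcal W\geq\e^Q\cZ(\Gamma_x)$ on $\mathcal G_x$.

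Set $\cZ^*=\cZ(\Gamma_x^c)+\max\{\cZ(\Gamma_x),\mathcal W\}$ and $Y=\log(\cZ^*/\cZ)\geq0$. Then $Y=0$ on $E_x$, while on $\mathcal G_x$,
\[
Y\geq\log\big(1+(\e^Q-1)\mu_t(\Gamma_x)\big)\geq Q\mu_t(\Gamma_x).
\]
Condition on the noise outside the middle slab. Both $\cZ^*$ and $E_x$ are increasing in the remaining noise. The Harris inequality gives
\[
\Cov(L_t,\1_{E_x})\geq\Cov(-Y,\1_{E_x})=\P(E_x)\,\E Y
\]
under this conditioning. Since $E_x$ is independent of the outside noise, we may average to obtain
\[
\Cov(L_t,\1_{E_x}|\F_{s-T/2})\geq qQ\,\nu_s(x),\quad\mbox{where }\nu_s(x)=\E[\mu_t(\Gamma_x)\1_{\mathcal G_x}|\F_{s-T/2}].
\]

The lattice splits into $Cb^2$ sublattices, on each of which the events $E_x$ are independent. By Bessel's inequality, the martingale increment $\E[L_t|\F_{s+T/2}]-\E[L_t|\F_{s-T/2}]$ has second moment at least $cb^{-2}q^2Q^2\sum_x\E\nu_s(x)^2$. Sum over $s$ in an arithmetic progression of step $T$, and average over its offset and over $t$. Since $\sigma(t)\leq CQ(mT)\leq Cm^\vep Q$, we obtain
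\begin{align}\label{nuL2}
\bE\sum_x\nu_s(x)^2\leq Cb^2q^{-2}m^{2\vep-1}.
\end{align}

\step2 We show that $\nu_s$ is too concentrated for \eqref{nuL2} to hold. By \eqref{H2}, $M(T,R)\geq(C_3-C)Q$ with probability at least $q$. Lemma~\ref{lem:box} (1$\cc$) with $n=5/q$ gives $r(15T/q)\geq K^{2d+2}Q$, if $C_3$ is large. So Lemma~\ref{lem:select} applies. Let $\cB_j(s,x)$ be the events of Proposition~\ref{prop:window} for the resulting windows, and put
\[
\Sigma=\sum_j\log n_j,\qquad\cB(s,x)=\Big\{\sum_j\1_{\cB_j(s,x)}\log n_j\geq\Sigma/20\Big\}\in\F_{s-T/2}.
\]
The intervals $[\tau_j,n_j^d\tau_j)$ are disjoint. Successive conditioning and Chernoff's bound give
\[
\P(\cB(s,x))\leq\e^{-\theta\Sigma/20}\prod_j2\leq\e^{-\theta\Sigma/40}\leq m^{-\theta'},\qquad\theta'=\frac\theta{3200d}.
\]
On the other hand, $\bP(\cB_j(s,X))\geq0.15$ for each $j$, and so $\bP(\cB(s,X))\geq0.1$.

By \eqref{disp2}, $|X|\leq C\sqrt{mT\,Q(mT)}$ with $\bP$-probability at least $0.99$. In two dimensions, the set $V$ of such lattice points has at most $Cm^{1+\vep}$ elements. By \eqref{basegood}, the Cauchy--Schwarz inequality and \eqref{nuL2},
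\[
0.05\leq\bE\sum_{x\in V}\1_{\cB(s,x)}\nu_s(x)\leq\big(Cm^{1+\vep-\theta'}\big)^{1/2}\big(Cb^2q^{-2}m^{2\vep-1}\big)^{1/2}.
\]
For $\vep\leq\theta'/4$, this fails once $m$ is large in terms of $(b,q)$.
\end{proof}

The constants $(b,q)$ affect only the threshold $m_1$ and not the exponent $\vep$. This is what allows the proposition to be iterated.

\subsection{Record scales}
The next lemma verifies \eqref{H1} and will also give tightness.

\begin{lem}\label{lem:modulus}
Suppose that $Q(t)\leq C_4(t/T)^{\vep/2}Q(T)$ for $\sqrt T\leq t\leq T$. Put $Q=Q(T)$, $R=\sqrt{TQ}$ and $F(s,x;t,y)=L(sT,xR;tT,yR)/Q$. There is a universal $\alpha>0$ such that, for every compact $\mathcal K\subset\{s<t\}$, every $k\geq1$ and all large $T$,
\[
\|F(\mathbf u)\|_k\leq C',\qquad\|F(\mathbf u)-F(\mathbf u')\|_k\leq C'|\mathbf u-\mathbf u'|^\alpha,\qquad\forall\;\mathbf u,\mathbf u'\in\mathcal K.
\]
Here $C'$ depends only on $(C_4,\mathcal K,k)$.
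\end{lem}
\begin{proof}
The first bound follows from Proposition~\ref{prop:upper} (3$\cc$). For the second, we may assume that $\delta=|\mathbf u-\mathbf u'|$ is small. By time reversal and the triangle inequality, we may also assume that only the terminal point moves. After a translation and a shear, we must compare $L(0,0;t,0)$ with $L(0,0;t',y)$, where $t$ is of order $T$, $|t-t'|\leq\delta T$ and $|y|\leq C'\delta R$.

Since $Q\leq C_*T$, Lemma~\ref{lem:micro} settles the case $\delta\leq T^{-1/(2\beta)}$, for a small universal $\beta\in(0,1/2)$. In the remaining case, put
\[
\tau=\delta^\beta T\geq\sqrt T,\qquad s=t-\tau,\qquad A=C'\delta^{\beta\vep/2}Q,\qquad j=\delta^{-\beta\vep/4},\qquad\rho=\sqrt{j\tau Q},
\]
so that $A\geq Q(6\tau)+\ell(6\tau)$. Let $I(t',y)=\int_{D_\rho}Z(0,0;s,z)P_{t'-s}(y-z)\d z$. We claim that
\begin{align}\label{lastslab}
|\log Z(0,0;t',y)-\log I(t',y)|\leq C'jA
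\end{align}
outside an event of probability $C'\delta^{-1}\e^{-j/C'}$. The lower bound on $Z$ follows from \eqref{Fub}, applied to the slab $[s,t']$. For the upper bound, \eqref{disp1} shows that paths in $D_\rho$ at time $s$ carry at least half of $Z(0,0;t',y)$, except with probability $C'\e^{-j/C'}$. Cover $D_\rho^2$ by at most $C'\delta^{-1}$ products of discs of radius $\sqrt{\tau A}$. Stationarity and Lemma~\ref{lem:box} (2$\cc$), with $\lambda=1/(2A)$, bound $L(s,\cdot\,;t',\cdot)$ on each product by $jA$, except with probability $C\e^{-j/2}$. This proves \eqref{lastslab}.

The same estimate holds for $(t,0)$. Comparing heat kernels gives $|\log I(t',y)-\log I(t,0)|\leq C'j\delta^{1-\beta}Q$ and $|\log P_{t'}(y)-\log P_t(0)|\leq C'\delta Q$. Hence $|F(\mathbf u)-F(\mathbf u')|\leq C'\delta^{\beta\vep/4}$ outside an event whose probability is smaller than any power of $\delta$. On that event, use the first bound of the lemma and the Cauchy--Schwarz inequality.
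\end{proof}

\begin{prop}\label{prop:all}
For all sufficiently large $T$ and all $m\geq1$,
\[
Q(mT)\geq c\,m^\vep Q(T)\qquad\mbox{and}\qquad\P(L_T\geq Q(T))\geq c.
\]
In particular, $cQ(T)\leq\sigma(T)\leq CQ(T)$.
\end{prop}
\begin{proof}
Call $T$ a {\bf record} if it maximizes $Q(t)t^{-\vep/2}$ over $[T_0,T]$.

\step1 There are arbitrarily large records. Indeed, the scale $T_0$ satisfies \eqref{H1} for some $\kappa$, by continuity. It satisfies \eqref{H2} with $b=2$ and some $q>0$, because the logarithm there is a nonconstant convex function of the noise and is thus unbounded above by Lemma~\ref{lem:Ehr}. Proposition~\ref{prop:propagate} shows that $Q(t)t^{-\vep/2}\to\infty$.

\step2 We show that large records satisfy \eqref{H1} and \eqref{H2} with universal $\kappa,b,q$. For \eqref{H1}, use Lemma~\ref{lem:modulus} and Kolmogorov's criterion. For \eqref{H2}, note that $\|L_T\|_{\exp}=Q(T)=Q$ at a record $T>T_0$. Let $m$ be a large universal constant, and put $A=2m^{-\vep/2}Q\geq Q(T/m)+\ell(T/m)$. We apply Proposition~\ref{prop:upper} at the scale $T/m$.

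Suppose that $\psi_T(\sqrt m)-\psi_T(0)\leq A$. By convexity for $z\leq\sqrt m$, and by part (1$\cc$) of that proposition for $z\geq\sqrt m$, we have $|\psi_T(z)-\psi_T(0)|\leq CA(1+z^2)$. Hence $\|L_T+\Delta(T)\|_{\exp}\leq CA$, and part (2$\cc$) gives $\Delta(T)\leq CA\log m$. Then $Q\leq Cm^{-\vep/2}(\log m)Q$, which is false for large $m$.

Therefore $\psi_T(k\sqrt m)\geq\psi_T(0)+kA\geq-2Q+kA$ for $k\geq1$. For each $\kappa'$, this gives $\P(L_T\geq(\kappa'+3)Q)\geq4q$ with $q=q(\kappa')>0$. By \eqref{tube}, there is $b=b(\kappa')$ such that
\[
\P\big(Z^b(0,z;T,y)\geq\tfrac12P_T(y-z)\e^{(\kappa'+3)Q}\big)\geq2q,\quad\forall\;z,y\in D_R.
\]
Since $P_T(y-z)\geq\e^{-2Q}/(2\pi T)$ and $Q/\log T\to\infty$, \eqref{Fub} gives, for all large records,
\begin{align}\label{H2all}
\P\Big(\log\iint_{D_R^2}Z^b(0,z;T,y)\d z\,\d y\geq\kappa'Q\Big)\geq q.
\end{align}
Taking $\kappa'=C_3\kappa$ proves \eqref{H2}.

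\step3 By Proposition~\ref{prop:propagate}, there is a universal $m_1>1$ such that $Q(mT')>m^\vep Q(T')$ for all large records $T'$ and all $m\geq m_1$. In particular, $(T',m_1T']$ contains another record. The set of records is closed, so every interval $[T,m_1T]$ with $T$ large contains a record $T'$. For $m\geq m_1^2$, we get $Q(mT)\geq(m/m_1)^\vep Q(T')\geq(m/m_1)^\vep Q(T)$. This proves the first assertion.

For the second, take a record $T'\in[T/(3m_1),T/3]$. Proposition~\ref{prop:upper} (3$\cc$) gives $Q(T)\leq CQ(T')$. By \eqref{H2all} at the scale $T'$ and Lemma~\ref{lem:connect},
\[
\P\big(L_T\geq(\kappa'-C)Q(T')\big)\geq q(\kappa')/2,
\]
where $C$ does not depend on $\kappa'$. Choose $\kappa'$ large. Finally, $\E L_T\leq0$ implies $\sigma(T)^2\geq cQ(T)^2$.
\end{proof}

\section{Application to scaling limits}\label{sec:limits}
Write $\sigma=\sigma(T)$ and $\widehat\cL_T(s,x;t,y)=L(sT,xR_T;tT,yR_T)/\sigma$. Then
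\begin{align}\label{hat}
\cL_T(s,x;t,y)=\widehat\cL_T(s,x;t,y)-\frac{|y-x|^2}{2(t-s)}-\frac{\log[2\pi T(t-s)]}\sigma.
\end{align}
By Proposition~\ref{prop:all}, $\sigma$ is comparable to $Q(T)$, the last term in \eqref{hat} tends to zero, and Lemma~\ref{lem:modulus} applies at every large scale. Kolmogorov's criterion shows that $\cL_T$ is tight and that its limits are locally H\"older continuous. It also shows that the supremum of $|\widehat\cL_T|$ over a compact set has all moments bounded uniformly in large $T$. In particular, moments pass to the limit.

For fixed $s<t$, cover $\R^4$ by unit cubes. Stationarity, a fifth-moment bound and a union bound show that the variables
\begin{align}\label{growth}
\sup_{x,y\in\R^2}\frac{|\widehat\cL_T(s,x;t,y)|}{1+|x|+|y|}
\end{align}
are tight.

\begin{lem}\label{lem:limit}
Every limit $\cL$ satisfies {\rm(1$\cc$)}, {\rm(2$\cc$)} and {\rm(4$\cc$)} of Theorem~\ref{thm:main}. Moreover, the nonnegative variable
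\[
\mathcal D=\cL(0,0;1,0)-\cL(0,0;\tfrac12,0)-\cL(\tfrac12,0;1,0)
\]
is positive with positive probability.
\end{lem}
\begin{proof}
Independence and the symmetries pass to the limit. Fix the finitely many times involved in (1$\cc$) or (4$\cc$). By Skorokhod's theorem, along a further subsequence we may assume that $\widehat\cL_T$ and the variables in \eqref{growth} converge almost surely. If $g_T\to g$ locally uniformly and $g_T(z)\leq C'-|z|^2/C'$ for a fixed $C'$, then
\[
\sigma^{-1}\log\int\e^{\sigma g_T(z)}R_T^2\,\d z\longrightarrow\max g,
\]
because $\sigma^{-1}\log R_T\to0$. The required quadratic bounds follow from \eqref{hat} and \eqref{growth}, locally uniformly in the endpoints. Applying this to the Chapman--Kolmogorov equation and to the formula for $h$ proves (1$\cc$) and (4$\cc$).

Put $U(z)=\widehat\cL(0,0;\frac12,z)$ and $V(z)=\widehat\cL(\frac12,z;1,0)$. These fields are independent and stationary. Suppose that $\mathcal D=0$ almost surely. Then $W=U+V$ satisfies $W(z)-W(0)\leq2|z|^2$ for all $z$. By stationarity and continuity, $|W(z)-W(z')|\leq2|z-z'|^2$ for all $z,z'$, so $W$ is constant. By independence, $U(z)-U(0)$ is deterministic, and it has mean zero. Stationarity and time reversal now show that $\widehat\cL(0,x;\frac12,y)$ does not depend on $(x,y)$.

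By \eqref{tube}, restricting paths to a disc of radius $|w|R_T/3$ around their common endpoint changes $\widehat\cL_T(0,0;\frac12,0)$ and $\widehat\cL_T(0,w;\frac12,w)$ by at most $(\log2)/\sigma$, outside an event of probability $C|w|^{-3}$. The two restricted variables are independent. Letting $T\to\infty$ and then $|w|\to\infty$ shows that $U(0)$ is independent of itself. This is impossible, since $\sigma(T/2)/\sigma(T)\geq c$ by Propositions~\ref{prop:upper} and~\ref{prop:all}.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:est}]
Part (1$\cc$) and the exponential moment in (2$\cc$) follow from Proposition~\ref{prop:upper} (3$\cc$) and Proposition~\ref{prop:all}. Along any convergent subsequence,
\[
\frac{2\Delta(T/2)-\Delta(T)}{\sigma(T)}\longrightarrow\E\mathcal D>0.
\]
By tightness, $\Delta(T/2)\geq c_*\sigma(T)$ for all large $T$. This completes (2$\cc$).

The upper bound in (3$\cc$) is \eqref{disp2}. Suppose that the lower bound fails, so that $\E\mu_T(|B_{T/2}|)/R_T\to0$ along a convergent subsequence. For every $\delta>0$, paths with $|B_{T/2}|\leq\delta R_T$ then carry half of the partition function with probability tending to one. Hence the maximum in the composition law for $\cL(0,0;1,0)$ at time $1/2$ is attained in $D_\delta$. Letting $\delta\to0$ gives $\mathcal D=0$, contrary to Lemma~\ref{lem:limit}.

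For (4$\cc$), put $p=1/\sigma(T)$ and use Proposition~\ref{prop:all}. For a large constant $k$, the scale $T/k$ has $2[Q(T/k)+\ell(T/k)]\leq\sigma(T)$. Proposition~\ref{prop:upper} (1$\cc$) at this scale gives $\mathcal E(p)\leq Ck/T$. Also, $\E\e^{pL_{kT}}\geq c\,\e^{Q(kT)/\sigma(T)}\geq\e$ if $k$ is large. Supermultiplicativity gives $\mathcal E(p)\geq1/(kT)$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Only (3$\cc$) remains. The variance is one by convergence of moments, and the mean is negative by Theorem~\ref{thm:est} (2$\cc$). Suppose that $\cL$ is a Gaussian field. For each $z$, the variable $\cL(0,0;1,0)-W(z)+2|z|^2$ is Gaussian and nonnegative, and hence deterministic. Here $W$ is as in the proof of Lemma~\ref{lem:limit}. So $W(z)-W(0)$ is deterministic, and it vanishes by stationarity. The maximum in the composition law is then attained at $z=0$. This gives $\mathcal D=0$, a contradiction.
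\end{proof}

\section{Some Gaussian inequalities and regularity estimates}\label{sec:aux}
Consider a logarithmic partition function $F=\log\int\e^{H_{s,t}(w)}\nu(\d w)$, where $\nu$ is a finite nonzero measure on paths. It is a convex and increasing function of the noise. It is also Lipschitz with constant $C_*\sqrt{t-s}$ along the Cameron--Martin space, and so satisfies Gaussian concentration. Conditioning on the integrals of $\xi$ over finitely many boxes preserves convexity and monotonicity. Therefore, finite-dimensional inequalities extend to this setting by martingale convergence. One of them is the Harris inequality \cite{Harris}: square-integrable increasing functions of independent variables have nonnegative covariance. Another is the following.

\begin{lem}\label{lem:Ehr}
$F$ has the law of $\psi(G)$ for a convex nondecreasing function $\psi$. If $a>0$ and $m\geq1$ satisfy $\psi(0)\geq-am$ and $\psi(z)\leq a(m+z^2)$ for $z\geq0$, then
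\begin{align}\label{CV}
|\psi(z)-\psi(0)|\leq3a(\sqrt m|z|+z^2),\quad\forall\;z\in\R.
\end{align}
\end{lem}
\begin{proof}
Let $\Phi$ be the distribution function of $G$. Ehrhard's inequality \cite{Ehrhard} states that, for a standard Gaussian measure $\P$ on $\R^k$, convex sets $A,A'$ and $\lambda\in[0,1]$,
\[
\Phi^{-1}\big(\P(\lambda A+(1-\lambda)A')\big)\geq\lambda\Phi^{-1}(\P(A))+(1-\lambda)\Phi^{-1}(\P(A')).
\]
Applied to the sublevel sets of a convex function $F$, it shows that $y\mapsto\Phi^{-1}(\P(F\leq y))$ is concave. Equivalently, the quantile function of $F$ composed with $\Phi$ is convex. This property is preserved under convergence in law.

For \eqref{CV}, the chord of $\psi$ over $[0,\sqrt m]$ has slope at most $3a\sqrt m$. This settles $z\leq\sqrt m$ by convexity. For larger $z$, we have $\psi(z)-\psi(0)\leq a(2m+z^2)\leq3az^2$.
\end{proof}

Next, we bound the regularity of $L$ at microscopic distances.

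\begin{lem}\label{lem:micro}
Let $\mathbf u=(s,x;t,y)$ and $\mathbf u'$ have durations at least one and coordinates in $[-N,N]$, with $|\mathbf u-\mathbf u'|\leq1\leq N$. For every $k\geq1$,
\[
\|L(\mathbf u)-L(\mathbf u')\|_k\leq C_*(k)N^4|\mathbf u-\mathbf u'|^{1/4}.
\]
Moreover, there is $\ell_*=\ell_*(\Lambda,\varrho)\geq1$ such that, for $t,\rho\geq1$,
\begin{align}\label{Xi}
\log\E\exp\{M(t,\rho)-\oM(t,\rho+1)\}\leq C\ell(t+\rho).
\end{align}
\end{lem}
\begin{proof}
Construct both bridges from one standard bridge $b$ on $[0,1]$, by Brownian scaling and adding affine functions. Let $H,H'$ be their energies, including the normalization by $\gamma$, and put $A=H-H'$. Let $\|b\|$ be the H\"older norm of $b$ of order $1/4$. Given $b$, the variable $A$ is Gaussian with mean bounded by $C_*|\mathbf u-\mathbf u'|$ and variance at most $C_*N^5|\mathbf u-\mathbf u'|^{1/2}(1+\|b\|^2)$.

Let $\mu$ be the law of $b$ reweighted by $\e^H$. For $\lambda>0$, Jensen's inequality gives
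\[
L(\mathbf u)-L(\mathbf u')\leq\mu(A)\leq\lambda^{-1}\big(\log E[\e^{H+\lambda A}]-E[H]\big).
\]
Take $\lambda=c_*N^{-3}|\mathbf u-\mathbf u'|^{-1/4}$. The Cauchy--Schwarz inequality and Fernique's theorem give $\E E[\e^{H+\lambda A}]\leq\e^{C_*N}$. The variable $E[H]$ is Gaussian with mean and variance bounded by $C_*N$. This bounds the positive part of the difference, and the negative part is symmetric.

By Kolmogorov's criterion with $k=64$, the H\"older seminorm $Y$ of order $1/8$ of $L(0,\cdot\,;t,\cdot)$ on $D_{\rho+1}^2$ satisfies $\E Y^{32}\leq C_*(t+\rho)^C$. We have $L\geq M(t,\rho)-1$ on a ball in $D_{\rho+1}^2$ of radius $(1+Y)^{-8}$. Hence $\e^{M(t,\rho)-\oM(t,\rho+1)}\leq C(1+Y)^{32}$, which proves \eqref{Xi}.
\end{proof}

Together with Gaussian concentration, this lemma also shows that $\E|L_t|$ and $\|L_t\|_{\exp}$ are continuous for $t\geq1$.

We use the entropy inequality in the following form. If $Y$ and $\zeta$ have mutual information $I$, then
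\begin{align}\label{DV}
\E f(Y,\zeta)\leq I+\sup_y\log\E\e^{f(y,\zeta)}.
\end{align}
When $Y$ is discrete, $I$ is at most the entropy of $Y$. The last lemma is the microscopic variance bound used in Proposition~\ref{prop:superlog}.

\begin{lem}\label{lem:CO}
Let $t\geq3$, sample $B$ from $\mu_t$, and let $I_s$ be the mutual information between $B_s$ and $\F_s$. Then
\[
(1+\sigma(t))^3\geq c_*\int_1^{t-1}\e^{I_s}\,\frac{\d s}s.
\]
\end{lem}
\begin{proof}
Write $\mathsf H$ for entropy and $\mathsf h$ for differential entropy. Partition the plane into congruent squares so small that $\phi(x-y)\geq c_*$ whenever $x,y$ share a square. Let $S$ be the square containing $B_s$, and let $\nu_s$ be the conditional law of $B_s$ given $\F_s$. The Malliavin derivative of $L_t$ at $(s,y)$ is $\sqrt\Lambda\,\mu_t(\varrho(y-B_s))$. The Clark--Ocone formula \cite[Section~1.3]{Nualart} and Jensen's inequality give
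\[
\sigma(t)^2=\Lambda\int_0^t\E\iint\phi(x-y)\nu_s(\d x)\nu_s(\d y)\,\d s\geq c_*\int_0^t\e^{-\mathsf H(S|\F_s)}\d s.
\]

Fix $s\in[1,t-1]$. Let $\mu^\circ$ be the polymer measure with the noise in $[s-1,s+1]$ removed, and put $H=H_{s-1,s+1}$. By Jensen's inequality, the relative entropy of $\mu_t$ with respect to $\mu^\circ$ is at most $\log\mu^\circ(\e^{2H})-2\mu^\circ(H)$, whose mean is at most $C_*$. Let $\mathscr G=\sigma(\xi,B_{s-1},B_{s+1})$ and $\bar B=(B_{s-1}+B_{s+1})/2$. Under $\mu^\circ$, the conditional density of $B_s$ is $\pi^{-1}\e^{-|y-\bar B|^2}$. The chain rule therefore gives
\[
-\mathsf h(B_s|\mathscr G)+\E|B_s-\bar B|^2\leq C_*.
\]
Comparing the law of $S$ with the weights $\sup_{y\in S}\e^{-|y-\bar B|^2}$ gives $\mathsf H(S|\mathscr G)\leq\E|B_s-\bar B|^2+C_*$. Consequently,
\[
\mathsf h(B_s|S,\F_s)\geq\mathsf h(B_s|S,\mathscr G)=\mathsf h(B_s|\mathscr G)-\mathsf H(S|\mathscr G)\geq-C_*.
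\]
It follows that $\mathsf H(S|\F_s)\leq\mathsf h(B_s|\F_s)+C_*=\mathsf h(B_s)-I_s+C_*$. In the plane, $\mathsf h(B_s)\leq2\log(C\E|B_s|)$, which is at most $\log[Cs(1+\sigma(t))]$ by \eqref{disp2}. Substituting these bounds proves the lemma.
\end{proof}

\end{document}
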